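\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{mainthm}{The Main Theorem}
\newtheorem*{flatthm}{The Flatness Theorem}
\newtheorem*{Theorem}{Theorem}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{Note}{Note}
\numberwithin{equation}{section}

\newcommand{\rk}[1]{\medskip\noindent\textbf{#1.}\ }
\newcommand{\F}{\mathbf F_2}
\newcommand{\bR}{\mathbf R}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\bq}{\mathbf q}
\newcommand{\bone}{\mathbf 1}
\newcommand{\cu}{\mathcal U}
\newcommand{\cs}{\mathcal S}
\newcommand{\ch}{\mathcal H}
\newcommand{\car}{\mathcal R}
\newcommand{\cn}{\mathcal N_{\bq}}
\newcommand{\ltwo}{L^2_{\bq}}
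\newcommand{\ol}{\overline}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Card}{Card}

\begin{document}

\title[Weighted $L^2$-cohomology in the intermediate range]
{Weighted $L^2$-cohomology of Coxeter groups\\ in the intermediate range}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Coxeter group, weighted $L^2$-cohomology, Singer Conjecture,
Charney--Davis Conjecture, division ring, Steenrod square}

\begin{abstract}
Davis, Dymara, Januszkiewicz and Okun calculated the weighted $L^2$-cohomology
of a complex on which a Coxeter group $W$ acts by reflections, provided the
multiparameter $\bq$ or its inverse lies in the closure of the region of
convergence of the growth series. We prove a vanishing theorem with no
convergence hypothesis: if the mod $2$ cohomology with compact supports is zero
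in dimensions $\le 2j$, then the weighted $L^2$-cohomology is zero in dimension
$j$. This holds for all $\bq\ge\bone$ when $W$ is right-angled, and for
$\bq=\bone$ when $W$ is arbitrary. The number $2j$ is optimal. For nerves which
are spheres, or generalized homology spheres mod $2$, we deduce the Generalized
Singer Conjecture for all right-angled Coxeter groups and the Singer Conjecture
for all Coxeter groups. The Charney--Davis Conjecture follows. We also show that
the Generalized Singer Conjecture fails for generalized homology spheres with
real coefficients.
\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

Let $(W,S)$ be a Coxeter system with $S$ finite, and let $\cs$ be the set of
spherical subsets of $S$, those which generate finite subgroups. Let $Z$ be a
finite CW complex with subcomplexes $(Z_s)_{s\in S}$, called mirrors. Gluing
copies of $Z$ along mirrors produces a $W$-complex $\cu=\cu(W,Z)$, and we assume
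that the action is proper. The basic example is the Davis complex $\Sigma$, whose
local structure is governed by the nerve $L$ of $(W,S)$.

A \emph{multiparameter} is a tuple $\bq=(q_s)_{s\in S}$ of positive numbers which
takes equal values on conjugate generators. It determines reduced weighted
$L^2$-cohomology spaces $\ltwo\ch^j(\cu)$, with von Neumann dimensions
$b^j_\bq(\cu)$; see \cite{dym,ddjo}. For $\bq=\bone$ these are the usual
$L^2$-Betti numbers. For integral $\bq$, the $b^j_\bq(\Sigma)$ are the
$L^2$-Betti numbers of buildings of thickness $\bq$.

Write $\car$ for the region of convergence of the growth series $W(\mathbf t)$
and put $Z^U:=\bigcup_{s\in U}Z_s$. The main theorem of Davis, Dymara,
Januszkiewicz and Okun \cite{ddjo} calculates $\ltwo\ch^*(\cu)$ for $\bq$ in
$\ol{\car}\cup\ol{\car^{-1}}$. In the second of these regions it reads
\begin{equation}\label{e:ddjo}
\ltwo\ch^j(\cu)\cong\bigoplus_{T\in\cs}H^j(Z,Z^{S-T};\bR)\otimes D_{S-T},
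\qquad \bq\in\ol{\car^{-1}},
\end{equation}
for certain Hilbert modules $D_{S-T}$. Thus $\ltwo\ch^j(\cu)=0$ whenever the
finite pairs $(Z,Z^{S-T})$ have no real cohomology in dimension $j$. For a single
parameter $q$, formula \eqref{e:ddjo} requires $q$ to be at least the exponential
growth rate of $W$, which can be arbitrarily large. Our purpose is to carry this
vanishing criterion all the way down to $\bq=\bone$.

\begin{mainthm}[Section~\ref{s:weights}]
Suppose that
\begin{equation}\label{e:hyp}
H^m(Z,Z^{S-T};\F)=0\quad\text{for all $T\in\cs$ and all $m\le 2j$.}
\end{equation}
Then $\ltwo\ch^j(\cu)=0$ in each of the following cases:
\begin{enumerate}[\upshape(a)]
\item $W$ is right-angled and $\bq\ge\bone$;
\item $W$ is arbitrary and $\bq=\bone$;
\item $W$ is arbitrary, $\bq\ge\bone$ and $j\le1$.
\end{enumerate}
\end{mainthm}

Hypothesis \eqref{e:hyp} says that $H^m_c(\cu;\F)=0$ for $m\le2j$. It is stronger
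than the hypothesis suggested by \eqref{e:ddjo} in two ways, and
Section~\ref{s:examples} shows that both are needed. There is no $q\ge1$ for
which $2j$ can be lowered to $2j-1$, and $\F$ cannot be replaced by $\bR$.

The principal conjecture of \cite{ddjo} about the intermediate range concerns the
case where $\Sigma$ is an $n$-manifold, or a homology manifold. This is the
Generalized Singer Conjecture \cite[Conjecture 14.7]{ddjo}. It predicts that
$\ltwo\ch^k(\Sigma)=0$ for $k>n/2$ and $\bq\le\bone$.

\begin{Theorem}[Theorem~\ref{t:singer} and Corollary~\ref{c:cd} in
Section~\ref{s:spheres}]
Suppose $L$ is a triangulation of $S^{n-1}$ or, more generally, a generalized
homology $(n-1)$-sphere over $\F$.
\begin{enumerate}[\upshape(a)]
\item The Generalized Singer Conjecture holds if $W$ is right-angled or if $n\le4$.
\item For every $W$, the ordinary $L^2$-cohomology of $\Sigma$ is concentrated in
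dimension $n/2$.
\item \textup{(The Charney--Davis Conjecture \cite{cd}.)} If $L$ is a flag complex
and $n=2k$, then $(-1)^k\sum_{T\in\cs}(-1/2)^{\Card(T)}\ge0$.
\end{enumerate}
\end{Theorem}

In \cite{ddjo} the conjecture is formulated for generalized homology spheres over
$\bR$. In that generality it is false: Example~\ref{ex:real} is a right-angled
counterexample with $n=7$.

Here is what was known. The Generalized Singer Conjecture was proved for
right-angled groups with $n\le4$ in \cite{ddjo}, following Davis--Okun \cite{do}.
Mogilski \cite{mog} treated other groups with $n\le4$, under restrictions on the
nerve. Okun \cite{okun} and Mogilski--Schreve \cite{ms} treated certain
barycentric subdivisions. The paper \cite{ms} also has vanishing results beyond
$\ol\car$, which assume convergence for suitable special subgroups. For
$\bq=\bone$, the case $n\le 4$ is due to Okun--Schreve \cite{os} for Coxeter
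groups, and the recent preprint \cite{oai} covers all closed aspherical
$4$-manifolds. In higher dimensions special families were known, such as
barycentric subdivisions of odd-dimensional spheres \cite{aos25}. Avramidi, Okun
and Schreve showed that the mod $p$ analog of the Singer Conjecture fails for odd
$p$ \cite{aos21}. They pointed out that it might hold for $p=2$, and for flag PL
spheres they reduced that case to minimal triangulations \cite{aos26}. Our proof
goes through this mod $2$ statement.

Two things are not done here. We do not prove the Main Theorem for a general
Coxeter group when $\bq\ne\bone$ and $j\ge2$. Nor do we give a formula like
\eqref{e:ddjo} in the dimensions where \eqref{e:hyp} fails.

The proof of the Main Theorem rests on a result about division rings. A group is
\emph{orderable} if it has a total order invariant under multiplication on both
sides. It is \emph{poly-free} if it has a finite subnormal series whose quotients
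are free, of any rank. Every Coxeter group has a subgroup of finite index with
both properties.

\begin{flatthm}[Theorem~\ref{t:flat} in Section~\ref{s:flat}]
Let $G$ be orderable and poly-free, and let $D$ be the division ring generated by
$\F G$ in its ring of Malcev--Neumann series. Then $D\otimes_{\F}D$, with the
diagonal action of $G$, is a flat $\F G$-module.
\end{flatthm}

By flatness, \eqref{e:hyp} forces the cohomology of $\cu/G$ with coefficients in
$D\otimes D$ to vanish in dimensions $\le2j$. On the other hand, a nonzero
$j$-dimensional class with coefficients in $D$ has a nonzero equivariant square,
which lies in dimension $2j$ (Section~\ref{s:squares}). So there is no such
class. Since ranks can only drop on reduction mod $2$, this settles the case
$\bq=\bone$ (Section~\ref{s:one}). We then raise the parameters $q_s$ one at a
time.

The idea of detecting a class by its square in characteristic $2$ was suggested
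by the anisotropy theorem of Papadakis--Petrotou \cite{pp} and by the use of the
van Kampen obstruction in \cite{ados}. Diagonal tensor products with $D$ were
used to construct flat modules by Jaikin-Zapirain and Linton \cite{jl}, in their
work on coherence.

\section{Weighted cochains of pairs}\label{s:pairs}

For a cell $c$ of $Z$, put $S(c):=\{s\in S\mid c\subseteq Z_s\}$. Properness means
that each $S(c)$ is spherical. We regard a cellular cochain on $\cu$ as a function
$\varphi(w,c)$, of $w\in W$ and a cell $c$ of $Z$, which depends on $w$ only
through the coset $wW_{S(c)}$. The coboundary $\delta$ is that of $Z$, applied in
the second variable. If $s_1\cdots s_l$ is a reduced expression for $w$, put
$q_w:=q_{s_1}\cdots q_{s_l}$. The norm of a real cochain is given by
\[
\|\varphi\|_\bq^2:=\sum_c\sum_u q_u\,\varphi(u,c)^2,
\]
where $u$ runs over the shortest representatives of the cosets in $W/W_{S(c)}$.

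Let $Y\subseteq Z$ be a subcomplex. Denote by $C^*_\bq(W;Z,Y)$ the complex of
cochains of finite norm which vanish for $c\subseteq Y$. Its reduced cohomology,
$\operatorname{Ker}\delta/\ol{\operatorname{Im}\delta}$, is denoted
$\ch^*_\bq(W;Z,Y)$. For $Y=\emptyset$ this is $\ltwo\ch^*(\cu)$. Similarly,
$C^*_c(W;Z,Y)$ denotes the complex of finitely supported \emph{$\F$-valued}
cochains which vanish for $c\subseteq Y$, and $H^*_c(W;Z,Y)$ is its cohomology.
When $W$ is replaced by a special subgroup $W_T$ in this notation, we keep only
the mirrors and the parameters indexed by $T$.

We use two known facts. First, $C^*_\bq(W;Z,Y)$ is a complex of finitely
generated Hilbert modules over the Hecke--von Neumann algebra $\cn$
\cite[Section 7]{ddjo}. Hence, for $Y\subseteq Y'\subseteq Z$, the sequence
\begin{equation}\label{e:weak}
\ch^j_\bq(W;Z,Y')\longrightarrow\ch^j_\bq(W;Z,Y)\longrightarrow\ch^j_\bq(W;Y',Y)
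\end{equation}
is weakly exact: the image of the first map is dense in the kernel of the second
(\cite{cg}, \cite[Theorem 1.21]{luck}; compare \cite[Theorem 15.1]{ddjo}).
Second, the calculation of cohomology with compact supports in
\cite{d98,ddjo06}, together with the Universal Coefficient Theorem, gives
\begin{equation}\label{e:compact}
H^m_c(\cu;\F)\cong\bigoplus_{T\in\cs}H^m(Z,Z^{S-T};\F)\otimes\F^{(W^T)}.
\end{equation}
Here $W^T$ is the set of elements of $W$ with right descent set $T$, and
$\F^{(W^T)}$ is the vector space with this basis.

\begin{lemma}\label{l:split}
Suppose $S(c)\subseteq T$ for every cell $c$ of $Z$ not in $Y$. For each shortest
representative $u$ of a coset in $W/W_T$, put $\varphi_u(v,c):=\varphi(uv,c)$,
$v\in W_T$. Then a cocycle $\varphi$ is zero in $\ch^j_\bq(W;Z,Y)$ if and only if
every $\varphi_u$ is zero in $\ch^j_\bq(W_T;Z,Y)$.
\end{lemma}

\begin{proof}
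By hypothesis the $\varphi_u$ can be prescribed independently. We have
$(\delta\varphi)_u=\delta(\varphi_u)$. Since $q_{uv}=q_uq_v$, we also have
$\|\varphi\|_\bq^2=\sum_u q_u\|\varphi_u\|_\bq^2$. So $C^*_\bq(W;Z,Y)$ is a
Hilbert direct sum of rescaled copies of $C^*_\bq(W_T;Z,Y)$. The closure of the
image of $\delta$ is the Hilbert sum of the corresponding closures.
\end{proof}

\section{Steenrod squares with local coefficients}\label{s:squares}

From now on, unadorned tensor products are over $\F$.

\rk{Complexes with an involution}
Let $E$ be a bounded cochain complex of $\F$-vector spaces with an involution
$\tau$. Let $x$ be an indeterminate of degree $1$. Denote by $H^*_\tau(E)$ the
cohomology of $E\otimes\F[x]$ with respect to the differential
$\delta+x(1+\tau)$. It is an $\F[x]$-module, and short exact sequences of
complexes with involution give long exact sequences. We need two further
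properties.
\begin{enumerate}[(i)]
\item \emph{If $H^m(E)=0$ for $m\le r$, then $H^m_\tau(E)=0$ for $m\le r$.}
Indeed, the filtration by powers of $x$ is finite in each degree, and its
quotients are copies of $E$ shifted upwards. Applying this to a mapping cone, we
see that an equivariant quasi-isomorphism induces an isomorphism on $H^*_\tau$.
\item \emph{If each $E^i$ is a free module over the group algebra of
$\langle\tau\rangle$, then $H^m_\tau(E)=0$ for large $m$.} If $E$ has a single
nonzero term, this holds because the kernel of $1+\tau$ equals its image. The
general case follows by induction on the number of terms.
\end{enumerate}

\begin{proposition}\label{p:square}
Let $(X,A)$ be a finite CW pair and $M$ a local system of $\F$-vector spaces on
$X$, possibly of infinite dimension. If $H^m(X,A;M\otimes M)=0$ for all
$m\le2j$, then $H^j(X,A;M)=0$.
\end{proposition}

\begin{proof}
The statement is homotopy invariant, so we may assume that $(X,A)$ is a finite
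simplicial pair. Put $C:=C^*(X,A;M)$ and $B:=(A\times X)\cup(X\times A)$. Let
$M\boxtimes M$ be the local system on $X\times X$ with fiber $M_y\otimes M_z$ at
$(y,z)$. Interchanging the factors defines an involution $\tau$ of $X\times X$ and
of this local system. Since there are finitely many cells, the cellular cochain
complex of $(X\times X,B)$ with coefficients in $M\boxtimes M$ is $C\otimes C$,
and $\tau(a\otimes b)=b\otimes a$.

Suppose $a\in C^j$ is a cocycle which is not a coboundary. Then $a\otimes a$ is
an invariant cocycle, so it defines a class $\alpha\in H^{2j}_\tau(C\otimes C)$.
Choose a linear form $\lambda$ on $C^j$ which kills the coboundaries and has
$\lambda(a)=1$. Then $\lambda\otimes\lambda$ is an equivariant cochain map from
$C\otimes C$ to the complex consisting of $\F$ in degree $2j$. For the latter
complex $H^*_\tau$ is free of rank one over $\F[x]$, and $\alpha$ maps to the
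generator. Hence,
\begin{equation}\label{e:nonzero}
x^r\alpha\ne0\quad\text{for all $r\ge0$.}
\end{equation}

Now take the barycentric subdivision of the product cell structure on
$X\times X$. Its simplices are the chains of cells $\sigma\times\sigma'$. A chain
is $\tau$-invariant only if each of its members has the form
$\sigma\times\sigma$, and such chains triangulate the diagonal $\Delta$. Let $E$
be the cochain complex of the subdivided pair $(X\times X,B)$ with coefficients in
$M\boxtimes M$. The subdivision map $E\to C\otimes C$ is an equivariant
quasi-isomorphism, so we can regard $\alpha$ as a class in $H^{2j}_\tau(E)$.
Restriction to $(\Delta,\Delta\cap B)\cong(X,A)$ gives an exact sequence
\[
0\longrightarrow E'\longrightarrow E\longrightarrow E''\longrightarrow0,
\qquad H^*(E'')=H^*(X,A;M\otimes M).
\]
The simplices outside $\Delta$ are freely permuted by $\tau$. By (ii), applied to
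$E'$, the map $H^m_\tau(E)\to H^m_\tau(E'')$ is injective for large $m$. By (i)
and the hypothesis, $H^{2j}_\tau(E'')=0$. So $\alpha$ restricts to zero, and
therefore so does $x^r\alpha$. For large $r$ this contradicts \eqref{e:nonzero}.
\end{proof}

\begin{Note}
The class $\alpha$ is Steenrod's external square \cite{se}. The last step is the
localization argument of Smith theory.
\end{Note}

\section{Some division rings}\label{s:division}

\rk{Crossed products}
A \emph{crossed product} $R=E*G$ of a division ring $E$ and a group $G$ is a
graded ring $R=\bigoplus_{g\in G}R_g$ in which $R_1=E$ and each $R_g$ contains a
unit $u_g$. A \emph{division ring of fractions} of $R$ is a division ring $D$
which contains $R$ and is generated by it. For a subgroup $H$ of $G$, let $D_H$ be
the division subring generated by $\bigoplus_{h\in H}R_h$. One calls $D$
\emph{Hughes-free} if the following holds: whenever $H$ is a finitely generated
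subgroup of $G$, $N$ is normal in $H$, and $H/N$ is infinite cyclic with generator
$tN$, the powers of $u_t$ are linearly independent over $D_N$. Since $u_t$
normalizes $D_N$, left and right independence are the same here.

Suppose $G$ is ordered. The formal series $\sum r_g$, $r_g\in R_g$, with
well-ordered support form a division ring $\wh R$, the \emph{Malcev--Neumann ring}
\cite{neu}. The series supported on a given subgroup form a division subring.
It follows that the division subring $D\subseteq\wh R$ generated by $R$ is
Hughes-free, because the elements of $D_Nu_t^i$ are supported on $Nt^i$ and these
cosets are disjoint.

We quote the following results.

\begin{theorem}\label{t:quoted}
Let $G$ be a countable orderable group and $R=E*G$ a crossed product.
\begin{enumerate}[\upshape(i)]
\item \textup{(Hughes \cite{hughes}.)} Any two Hughes-free division rings of
fractions of $R$ are isomorphic by an isomorphism which is the identity on $R$.
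\item \textup{(Cohn \cite{cohn}, Lewin \cite{lewin}, Lewin--Lewin \cite{ll}; see
also \cite{jz}.)} If $G$ is free, then $R$ is a free ideal ring, so it has global
dimension at most $1$. Its Hughes-free division ring of fractions is its universal
field of fractions. This is the ring obtained from $R$ by universally inverting a
certain set of square matrices, the full matrices.
\item \textup{(Jaikin-Zapirain and L\'opez-\'Alvarez \cite{jla}.)} The rank of a
matrix over $\bQ G$, taken over the Hughes-free division ring of fractions of
$\bQ G$, equals its von Neumann rank, that is, the von Neumann dimension of the
closure of the image of the induced map $\ell^2(G)^a\to\ell^2(G)^b$.
\end{enumerate}
\end{theorem}

Parts (i) and (iii) hold for all locally indicable groups, a class which contains
the orderable ones. All groups below are countable. Write $\F((G))$ for the
Malcev--Neumann ring of $\F G$, and $D(G)$ for the division subring generated by
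$\F G$.

\begin{lemma}[Compare \cite{bd}]\label{l:tor}
Let $R$ be a crossed product of a division ring of characteristic $2$ and a free
group, and let $D$ be its Hughes-free division ring of fractions. If a left
$R$-module $V$ embeds in a left $D$-module, then $\Tor_i^R(D,V)=0$ for all $i>0$.
\end{lemma}

\begin{proof}
By Theorem~\ref{t:quoted}(ii), $\Tor_i^R$ vanishes for $i\ge2$. So
$\Tor^R_1(D,-)$ preserves injections. Since $D$-modules are free, it is enough to
prove that $\Tor_1^R(D,D)=0$.

An $R$-module is a $D$-module exactly when every full matrix acts invertibly on
it. This property is preserved by extensions. Also, $R$-linear maps between
$D$-modules are $D$-linear. Hence $\Ext^1_R(D,M)=0$ for every $D$-module $M$. For
$M=\Hom_{\F}(D,\F)$, this $\Ext$ group is the dual of $\Tor_1^R(D,D)$.
\end{proof}

\rk{Reduction mod $2$}
For residually torsion-free nilpotent groups, the inequality of Betti numbers
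given by the next lemma appears in \cite{aos24} and \cite[Section 3]{aos26}. We
include a direct proof.

\begin{lemma}\label{l:rank}
Let $G$ be orderable. The von Neumann rank of a matrix over $\bZ G$ is at least
the rank over $D(G)$ of its reduction mod $2$.
\end{lemma}

\begin{proof}
Let $\Lambda$ be the inverse limit of the rings $(\bZ/2^m)((G))$ of series with
well-ordered support. Its elements are the series with coefficients in the
$2$-adic integers whose reduction modulo each $2^m$ has well-ordered support. The
ring $\Lambda$ is torsion-free and $2$-adically complete, and
$\Lambda/2\Lambda=\F((G))$. So a square matrix over $\Lambda$ is invertible as
soon as its reduction mod $2$ is. In particular, every nonzero element of
$\Lambda$ is a power of $2$ times a unit, and $\Lambda[1/2]$ is a division ring.

The same applies to each subgroup of $G$. The argument with supports given above
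then shows that the division subring of $\Lambda[1/2]$ generated by $\bQ G$ is
Hughes-free. By Theorem~\ref{t:quoted}(i) and (iii), von Neumann rank equals rank
over $\Lambda[1/2]$. A matrix whose reduction has rank $r$ over $D(G)$ has an
$r\times r$ submatrix which is invertible over $\F((G))$. This submatrix is
invertible over $\Lambda$.
\end{proof}

\section{The Flatness Theorem}\label{s:flat}

Tensor products of left $\F G$-modules carry the diagonal action.

\begin{theorem}[The Flatness Theorem]\label{t:flat}
Let $G$ be orderable and poly-free, and put $D=D(G)$. Then $D\otimes D$ is a flat
left $\F G$-module.
\end{theorem}

\begin{proof}
We will show that for every left $\F G$-module $N$,
\begin{equation}\label{e:tor}
\Tor_i^{\F G}(D,N\otimes D)=0\quad\text{for all $i>0$.}
\end{equation}
Let us first see why this suffices. Convert left modules into right modules, and
conversely, by means of $g\mapsto g^{-1}$. Then
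$\Tor_i^{\F G}(M,M')=H_i(G;M\otimes M')$ \cite[III.2]{brown}. The map
$g\mapsto g^{-1}$ makes the opposite ring of $D$ a Hughes-free division ring of
fractions of $\F G$. By Theorem~\ref{t:quoted}(i), it therefore extends to an
anti-automorphism of $D$. So the conversion takes the right module $D$ to the left
module $D$, and
\[
\Tor_i^{\F G}(D,N\otimes D)\cong H_i(G;D\otimes N\otimes D)\cong
\Tor_i^{\F G}(N,D\otimes D).
\]

We prove \eqref{e:tor} by induction on the length of a subnormal series with free
quotients. It is clear for the trivial group. Suppose that $H$ is normal in $G$,
that $\Phi:=G/H$ is free, and that \eqref{e:tor} holds for $H$.

\rk{Step 1: an intermediate ring}
Put $E:=D_H=D(H)$. Conjugation by $G$ preserves $\F H$ and hence $E$. Choose a
representative $g_f\in G$ for each coset $f\in\Phi$. The series in $Eg_f$ are
supported on the coset $f$. So the subring of $D$ generated by $E$ and $G$ is a
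crossed product,
\[
R=\bigoplus_{f\in\Phi}Eg_f=E*\Phi,
\]
and $R\cong E\otimes_{\F H}\F G$ as a right $\F G$-module. If $\Psi$ is a subgroup
of $\Phi$, then the division subring of $D$ generated by $E*\Psi$ consists of
series supported on the preimage of $\Psi$ in $G$. It follows, by disjointness of
cosets again, that $D$ is a Hughes-free division ring of fractions of $E*\Phi$.

\rk{Step 2: change of rings}
Since $D$ is a left vector space over $E$, the $\F H$-module $N\otimes D$ is a
direct sum of copies of $N\otimes E$. By the inductive hypothesis,
\[
\Tor_i^{\F G}(R,N\otimes D)=\Tor_i^{\F H}(E,N\otimes D)=0\quad\text{for $i>0$.}
\]
So $R\otimes_{\F G}-$ takes a free resolution of $N\otimes D$ to a free resolution
of the $R$-module
\[
V:=R\otimes_{\F G}(N\otimes D).
\]
Hence $\Tor_i^{\F G}(D,N\otimes D)=\Tor_i^R(D,V)$. By Lemma~\ref{l:tor}, it
remains to embed $V$ in a left $D$-module.

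\rk{Step 3: a graded bimodule}
Put $P:=R\otimes_{\F G}(N\otimes R)$. Multiplication on the two outer factors
makes $P$ an $R$-bimodule, and $V=P\otimes_RD$. For $r\in R_a$ and $r'\in R_b$,
give $r\otimes n\otimes r'$ the degree $ab\in\Phi$. The defining relations
\[
rg\otimes n\otimes r'=r\otimes gn\otimes gr',\qquad g\in G,
\]
are homogeneous. So $P=\bigoplus_{f\in\Phi}P_f$, with
$R_aP_fR_b\subseteq P_{afb}$. Since $g_f$ is a unit, right multiplication by $g_f$
is a bijection $P_1\to P_f$. Thus $P=P_1\otimes_ER$ as a right $R$-module, and
\begin{equation}\label{e:V}
V=P_1\otimes_ED.
\end{equation}

\rk{Step 4: completion}
Order the free group $\Phi$, and let $\wh R$ be the Malcev--Neumann ring of
$E*\Phi$. By Step~1 and Theorem~\ref{t:quoted}(i), we may identify $D$ with the
division subring of $\wh R$ generated by $R$. Let $\wh P$ be the group of series
$\sum p_f$, $p_f\in P_f$, with well-ordered support. The product of two
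well-ordered subsets of $\Phi$ is well-ordered, and each of its elements is a
product in only finitely many ways. So the usual multiplication of series makes
$\wh P$ an $\wh R$-bimodule. In particular, $\wh P$ is a left $D$-module, and
\[
\theta\colon V=P\otimes_RD\longrightarrow\wh P,\qquad p\otimes d\longmapsto pd,
\]
is a map of left $R$-modules.

Choose a basis $(p_i)$ of $P_1$ as a right $E$-vector space. By \eqref{e:V}, any
$v\in V$ is a finite sum $\sum_ip_i\otimes d_i$. Write $d_i=\sum_fe_{i,f}g_f$ with
$e_{i,f}\in E$. The component of $\theta(v)$ in degree $f$ is
$\bigl(\sum_ip_ie_{i,f}\bigr)g_f$. If $\theta(v)=0$, then every $e_{i,f}$ is zero,
and so $v=0$. Thus $\theta$ is the required embedding.
\end{proof}

\section{The case $\bq=\bone$}\label{s:one}

\begin{theorem}\label{t:unweighted}
Let $G$ be orderable and poly-free. Let $(\tilde X,\tilde A)$ be a regular
covering, with deck group $G$, of a finite CW pair $(X,A)$; the spaces need not be
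connected. Suppose $H^m_c(\tilde X,\tilde A;\F)=0$ for all $m\le2j$. Then
$H^j(X,A;D(G))=0$, and the reduced $L^2$-cohomology of $(\tilde X,\tilde A)$
vanishes in dimension $j$.
\end{theorem}

\begin{proof}
Put $D=D(G)$. The cellular chain complex $C_*$ of $(\tilde X,\tilde A)$ consists
of free $\bZ G$-modules of finite ranks $c_i$. The complex of finitely supported
mod $2$ cochains is $C^*_c=\Hom_{\bZ G}(C_*,\F G)$. For any left $\F G$-module
$M$, we have $C^*(X,A;M)=C^*_c\otimes_{\F G}M$. By Theorem~\ref{t:flat},
\[
H^m(X,A;D\otimes D)=H^m_c(\tilde X,\tilde A;\F)\otimes_{\F G}(D\otimes D)=0
\quad\text{for $m\le2j$.}
\]
By Proposition~\ref{p:square}, $H^j(X,A;D)=0$.

The coboundary maps with coefficients in $D$ and in $\ell^2(G)$ are given by the
same matrices $\delta^i$ over $\bZ G$. In each case the dimension of the
$j^{\mathrm{th}}$ (reduced) cohomology is
$c_j-\operatorname{rank}\delta^j-\operatorname{rank}\delta^{j-1}$, for the
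appropriate notion of rank. By Lemma~\ref{l:rank}, the $j^{\mathrm{th}}$
$L^2$-Betti number is at most $\dim_DH^j(X,A;D)=0$.
\end{proof}

Finitely generated right-angled Artin groups are orderable \cite{dt}. They are
also poly-free \cite{hs}: the kernel of the retraction which kills one generator
acts freely on the tree of the corresponding HNN extension, so it is free. Both
properties pass to subgroups.

\begin{corollary}\label{c:one}
Let $W$ be any Coxeter group. If $H^m_c(W;Z,Y)=0$ for all $m\le2j$, then
$\ch^j_\bone(W;Z,Y)=0$.
\end{corollary}

\begin{proof}
By Haglund--Wise \cite{hw}, some subgroup $G$ of finite index in $W$ embeds in a
finitely generated right-angled Artin group. So $G$ is orderable and poly-free.
Being torsion-free, it acts freely on $\cu$, and there are finitely many orbits of
cells. Apply Theorem~\ref{t:unweighted} to $(\cu(W,Z),\cu(W,Y))$.
\end{proof}

\section{Raising the weights}\label{s:weights}

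Call a generator $s$ \emph{right-angled} if $m_{st}\in\{2,\infty\}$ for all
$t\ne s$, where $m_{st}$ is the order of $st$. Such a generator is conjugate to no
other, so $q_s$ can be varied by itself.

\begin{lemma}\label{l:retract}
If $s$ is right-angled, then $H^*_c(W_{S-s};Z,Y\cup Z_s)$ is a direct summand of
$H^*_c(W;Z,Y)$.
\end{lemma}

\begin{proof}
Extension by zero in the first variable defines a cochain map
\[
\iota\colon C^*_c(W_{S-s};Z,Y\cup Z_s)\longrightarrow C^*_c(W;Z,Y).
\]
Let $\pi\colon W\to W_{S-s}$ be the retraction which kills $s$. For
$\varphi\in C^*_c(W;Z,Y)$, put
\[
(\rho\varphi)(v,c):=\sum_{\pi(w)=v}\varphi(w,c).
\]
This is finitely supported and depends on $v$ only through $vW_{S(c)-s}$. If
$c\subseteq Z_s$, the terms indexed by $w$ and $ws$ are equal, so the sum is zero
in $\F$. Hence $\rho$ takes values in $C^*_c(W_{S-s};Z,Y\cup Z_s)$. It commutes
with $\delta$, and $\rho\iota$ is the identity.
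\end{proof}

\begin{theorem}\label{t:main}
Suppose that $\bq\ge\bone$ and that every generator $s$ with $q_s>1$ is
right-angled. If $H^m_c(W;Z,Y)=0$ for all $m\le2j$, then $\ch^j_\bq(W;Z,Y)=0$.
\end{theorem}

\begin{proof}
We argue, for all $W$, $Z$ and $Y$ at once, by induction on the number of
generators with $q_s>1$. If there are none, use Corollary~\ref{c:one}. Otherwise
choose such a generator $s$ and put $Y':=Y\cup Z_s$. We show that in
\eqref{e:weak} the first term and the second map are both zero. The theorem then
follows from weak exactness.

By Lemma~\ref{l:retract} and the inductive hypothesis,
$\ch^j_\bq(W_{S-s};Z,Y')=0$. A cell $c$ not in $Y'$ has $S(c)\subseteq S-s$. So
Lemma~\ref{l:split} gives $\ch^j_\bq(W;Z,Y')=0$.

Let $\bq'$ be obtained from $\bq$ by replacing $q_s$ with $1$. Let
$\varphi\in C^j_\bq(W;Z,Y)$ be a cocycle and $\psi$ its restriction to $(Y',Y)$.
Since $\bq'\le\bq$, the $\bq'$-norm of $\varphi$ is finite. By the inductive
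hypothesis, $\varphi$ is zero in $\ch^j_{\bq'}(W;Z,Y)$. Hence $\psi$ is zero in
$\ch^j_{\bq'}(W;Y',Y)$.

Put $T:=\{s\}\cup\{t\mid m_{st}=2\}$. If $c$ is a cell of $Y'$ not in $Y$, then
$S(c)$ is spherical and contains $s$; as $s$ is right-angled, $S(c)\subseteq T$.
By Lemma~\ref{l:split}, each component $\psi_u$ is zero in
$\ch^j_{\bq'}(W_T;Y',Y)$. Now $s$ is central in $W_T$, so it occurs at most once
in a reduced expression for an element of $W_T$. The $\bq$-norm and the
$\bq'$-norm on cochains for $W_T$ are therefore equivalent. So each $\psi_u$ is
zero in $\ch^j_\bq(W_T;Y',Y)$. By Lemma~\ref{l:split} again, $\psi$ is zero in
$\ch^j_\bq(W;Y',Y)$.
\end{proof}

In dimensions $0$ and $1$ no condition on the generators is needed.

\begin{proposition}\label{p:low}
Let $W$ be any Coxeter group and let $\bq\ge\bone$. If $j\le1$ and
$H^m_c(\cu;\F)=0$ for all $m\le2j$, then $\ltwo\ch^j(\cu)=0$.
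\end{proposition}

\begin{proof}
A cochain of finite $\bq$-norm is square summable. So the case $j=0$ follows from
Corollary~\ref{c:one}. Let $j=1$. We may replace $Z$ by one of its components.
By Lemma~\ref{l:split}, and the same splitting for finitely supported cochains, we
may also discard the generators whose mirrors are empty. Then $\cu$ is connected.

If $W$ is amenable, it has subexponential growth \cite[Proposition 3.10]{ddjo},
so $\bq\in\ol{\car^{-1}}$. By \eqref{e:compact}, the groups $H^1(Z,Z^{S-T})$
vanish with coefficients in $\F$, hence also with coefficients in $\bR$. Now
apply \eqref{e:ddjo}.

If $W$ is not amenable, then $\delta$ has closed image on square summable
$0$-cochains, by Kesten's criterion. By Corollary~\ref{c:one}, a $1$-cocycle
$\varphi$ of finite $\bq$-norm is therefore equal to $\delta f$ for some square
summable $f$. For $\varepsilon>0$, the function
$f_\varepsilon:=\operatorname{sign}(f)\max(|f|-\varepsilon,0)$ has finite support.
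On each edge, $|\varphi-\delta f_\varepsilon|\le\min(|\varphi|,2\varepsilon)$. By
dominated convergence, $\delta f_\varepsilon\to\varphi$ in the $\bq$-norm.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
By \eqref{e:compact}, hypothesis \eqref{e:hyp} gives $H^m_c(\cu;\F)=0$ for
$m\le2j$. Cases (a) and (b) follow from Theorem~\ref{t:main} with $Y=\emptyset$.
Case (c) is Proposition~\ref{p:low}.
\end{proof}

\begin{Note}
Removing one generator at a time is the method of \cite{do} and
\cite[Section 16]{ddjo}. The truncation $f_\varepsilon$ is standard in discrete
potential theory; it is also used in \cite{oai}.
\end{Note}

\section{Nerves which are spheres}\label{s:spheres}

A finite simplicial complex $L$ is a \emph{generalized homology $(n-1)$-sphere}
over a field (a $GHS^{n-1}$) if the link of every simplex $T$, including the empty
one, has the homology of $S^{n-1-\Card(T)}$ over that field. A $GHS^{n-1}$ over
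$\F$ is one over $\bR$, since real Betti numbers are bounded by mod $2$ Betti
numbers and have the same alternating sum. If the nerve is a $GHS^{n-1}$ over
$\bR$, then Poincar\'e duality holds in the form
\begin{equation}\label{e:pd}
b^k_\bq(\Sigma)=b^{n-k}_{\bq^{-1}}(\Sigma)
\end{equation}
(\cite{dym}, \cite[Proposition 14.1]{ddjo}). For any nerve, by
\cite[Proposition 7.4]{ddjo},
\begin{equation}\label{e:euler}
\sum_k(-1)^kb^k_\bq(\Sigma)=\frac1{W(\bq)}
=\sum_{T\in\cs}\frac{(-1)^{\Card(T)}}{W_T(\bq^{-1})}.
\end{equation}

\begin{theorem}\label{t:singer}
Suppose the nerve of $(W,S)$ is a $GHS^{n-1}$ over $\F$.
\begin{enumerate}[\upshape(a)]
\item Suppose $W$ is right-angled or $n\le4$. Then $\ltwo\ch^k(\Sigma)=0$ if
$\bq\ge\bone$ and $k<n/2$, and also if $\bq\le\bone$ and $k>n/2$.
\item For every $W$, we have $b^k_\bone(\Sigma)=0$ for $k\ne n/2$. If $n$ is even,
then $b^{n/2}_\bone(\Sigma)=(-1)^{n/2}/W(\bone)$.
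\end{enumerate}
\end{theorem}

\begin{proof}
In the cellulation of $\Sigma$ by Coxeter cells, the link of each vertex is $L$.
So $\Sigma$ is a homology $n$-manifold over $\F$. It is contractible, and hence
$H^m_c(\Sigma;\F)\cong H_{n-m}(\Sigma;\F)=0$ for $m<n$. Thus
Theorem~\ref{t:main} and Proposition~\ref{p:low} give the asserted vanishing for
$k<n/2$. (If $n\le4$, then $k<n/2$ implies $k\le1$.) The rest follows from
\eqref{e:pd} and \eqref{e:euler}.
\end{proof}

\begin{corollary}[The Charney--Davis Conjecture]\label{c:cd}
Let $L$ be a flag complex which is a $GHS^{2k-1}$ over $\F$. Let $f_i$ be its
number of $i$-simplices, with $f_{-1}=1$. Then
\[
(-1)^k\sum_{i\ge-1}\left(-\tfrac12\right)^{i+1}f_i\ge0.
\]
\end{corollary}

\begin{proof}
Let $W$ be the right-angled Coxeter group with nerve $L$. By \eqref{e:euler} and
Theorem~\ref{t:singer}(b), the left side equals $b^k_\bone(\Sigma)$.
\end{proof}

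A building of finite thickness $\bq$ with a chamber transitive automorphism group
has $L^2$-Betti numbers $b^k_\bq(\Sigma)$ \cite[Theorem 13.8]{ddjo}. This gives
the following.

\begin{corollary}
If such a building is right-angled and its nerve is a $GHS^{n-1}$ over $\F$, then
its reduced $L^2$-cohomology vanishes in dimensions $<n/2$, whatever its
thickness.
\end{corollary}

\section{Sharpness of the hypothesis}\label{s:examples}

In this section $W$ is right-angled and $\cu=\Sigma$. We use the K\"unneth Formula
for joins of nerves \cite[Theorem 15.1]{ddjo}.

\begin{example}[The number $2j$ is optimal]\label{ex:polygon}
Fix $q\ge1$ and $j\ge1$. If the nerve is a $p$-gon, the Euler characteristic
\eqref{e:euler} is $(1-(p-2)q+q^2)/(1+q)^2$. For large $p$ it is negative, so
$b^1_q>0$. Let $L$ be the join of $j$ such polygons. Then $b^j_q(\Sigma)>0$. But
$\Sigma\cong\bR^{2j}$, so $H^m_c(\Sigma;\F)=0$ for $m\le2j-1$.
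\end{example}

\begin{example}[Real coefficients do not suffice]\label{ex:real}
We construct a flag complex $L$ which is a $GHS^6$ over $\bR$, and a
multiparameter $\bq\le\bone$, such that $b^4_\bq(\Sigma)>0$.

Let $I$ be the boundary of the regular icosahedron. The group
$\Gamma=\{\pm1\}^2$ acts on
\[
S^6=I*I*S^0\subset\bR^3\times\bR^3\times\bR,
\]
the element $(\epsilon_1,\epsilon_2)$ acting on the three factors by the scalars
$\epsilon_1$, $\epsilon_2$ and $\epsilon_1\epsilon_2$. This action preserves
orientation. So $Q:=S^6/\Gamma$ is a homology manifold over $\bR$ with the real
homology of $S^6$. No simplex has two vertices in the same orbit, so $Q$ is a
regular cell complex whose cells are simplices. The cells which avoid the vertex
$S^0/\Gamma$ form the simplicial complex $J:=(I/\pm1)*(I/\pm1)$. Here $I/\pm1$ is
the six-vertex projective plane. Its $1$-skeleton is a complete graph, and so
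contains $K_{3,3}$. Thus $J$ contains $A:=K_{3,3}*K_{3,3}$. This is the join of
four $3$-point sets, and it is a flag complex.

Let $L$ be the barycentric subdivision of $Q$ relative to $A$. Its vertices are
those of $A$ together with the cells of $Q$ not in $A$. Its simplices are the sets
$\sigma\cup\{c_1,\dots,c_r\}$, $r\ge0$, where $\sigma$ is a possibly empty simplex
of $A$, the cells $c_i$ are not in $A$, and $\sigma<c_1<\dots<c_r$. So $A$ is a
full subcomplex of $L$. To see that $L$ is flag, take a set of pairwise adjacent
vertices. Those in $A$ span a simplex $\sigma$ of $A$, and the others form a chain
$c_1<\dots<c_r$. The vertices of $\sigma$ span a face of $c_1$. This face lies in
the simplicial complex $J$, so it equals $\sigma$.

Put $q_s=1$ for the vertices of $A$ and $q_s=\varepsilon$ for the other vertices
of $L$. In the weighted chain complex of $\Sigma$ given by Coxeter cells, each
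$T\in\cs$ contributes a summand of dimension $\prod_{s\in T}q_s/(1+q_s)$
\cite[Section 7]{ddjo}. The simplices of $A$ give a subcomplex, induced from the
special subgroup with nerve $A$. A nerve consisting of three points has
$b^1_\bone=1/2$, so this subcomplex has fourth Betti number $1/16$. The remaining
summands have total dimension $O(\varepsilon)$. Hence
$b^4_\bq(\Sigma)\ge1/16-O(\varepsilon)$, which is positive for small
$\varepsilon$.

Since $4>7/2$, this disproves \cite[Conjecture 14.7]{ddjo} with real
coefficients. By \eqref{e:pd}, we also have $b^3_{\bq^{-1}}(\Sigma)>0$, although
$H^m_c(\Sigma;\bR)=0$ for $m\le6$. So the Main Theorem is false with $\bR$ in
place of $\F$.
\end{example}

\begin{Note}
Avramidi \cite{av} earlier disproved a rational analog of the Singer Conjecture,
for closed manifolds with rationally acyclic universal cover.
\end{Note}

\section{Other groups and the remaining case}\label{s:final}

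Theorem~\ref{t:unweighted} does not involve reflections, and it has the following
consequence.

\begin{corollary}
Let $M$ be a closed aspherical $n$-manifold. Suppose $\pi_1(M)$ has a subgroup $G$
of finite index which is orderable and poly-free, for example one which embeds in
a finitely generated right-angled Artin group. Then the $L^2$-Betti numbers of the
universal cover of $M$ vanish outside dimension $n/2$.
\end{corollary}

\begin{proof}
The cover of $M$ corresponding to $G$ is homotopy equivalent to a finite complex.
By Poincar\'e duality, $H^m(G;\F G)=0$ for $m<n$. Theorem~\ref{t:unweighted} gives
the vanishing below $n/2$, and duality gives it above $n/2$.
\end{proof}

It is natural to conjecture that \eqref{e:hyp} implies $\ltwo\ch^j(\cu)=0$ for
every Coxeter group and every $\bq\ge\bone$. Our argument does not prove this. The
proof of Theorem~\ref{t:main} changes a single parameter $q_s$, and it needs the
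weight along a wall of type $s$ to be essentially independent of $q_s$. If some
$m_{st}$ with $t\ne s$ is odd, then $q_s$ cannot be changed alone. One can still
change the weights on a family of disjoint walls, but the resulting weights need
not come from a Hecke algebra, and we do not know the weak exactness of
\eqref{e:weak} for them.

\end{document}
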